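# A regularity theory for mass minimising currents in polyhedral complexes, with Almgren's bound in non-negative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $m$-dimensional mass minimising integral current in a locally finite Euclidean polyhedral complex is real analytic away from a closed set of Hausdorff dimension at most $m-1$. No assumption is made on the codimension, the multiplicity or the curvature. The result therefore applies to locally finite Euclidean buildings, cube complexes and piecewise flat manifolds. When the complex has non-negative curvature the bound improves to $m-2$, which extends Almgren's theorem to polyhedral Alexandrov spaces. Both bounds are sharp, and both follow from one local theorem for products of a Euclidean space with a polyhedral cone.

# Part 1. Introduction, the main theorems, and notation

Almgren's theorem [Alm], reproved by De Lellis and Spadaro [DS1, DS2, DS3], says that an $m$-dimensional area minimising integral current in a Riemannian manifold is smooth in the interior away from a closed set of dimension at most $m-2$. Since the work of Ambrosio and Kirchheim [AK], the Plateau problem for integral currents can also be solved in many metric spaces. The most basic singular examples are polyhedral complexes. Energy minimising *maps* into such spaces have a well developed regularity theory, which began with Gromov and Schoen [GS]. For mass minimising *currents* of general dimension and codimension it has, as far as we know, remained open whether they are even smooth almost everywhere.

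Here we answer this question and find the optimal size of the singular set. Its dimension is at most $m-1$ in every locally finite Euclidean polyhedral complex (Theorem A), and at most $m-2$ if the complex is non-negatively curved (Theorem B).

**Guide to the paper:** The results are stated in Section 1.2. Part 2 collects the known facts that we use and reduces Theorems A and B to a local statement, Theorem C. Part 3 proves Theorem C.

## 1.1. Minimisers in singular spaces

Inside a top-dimensional cell, Almgren's theorem applies. The difficulty is the set where the current meets a cell of lower dimension, through which its sheets may pass from one adjacent cell to another. A priori this set could be a Cantor set of positive measure. Excluding this is a unique continuation problem for a current with multiplicity, whose sheets cannot be averaged in the directions transverse to the cell.

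The closest earlier results are the following.

- Almgren's theorem holds in $C^{2,\alpha}$ submanifolds [NR].
- Regularity on an open dense set holds in Hilbert spaces [ADS].
- In codimension one there are partial regularity theorems in spaces with lower Ricci bounds [MS], in locally polyhedral domains [EL] and in certain singular manifolds [Wan].
- Minimal discs in CAT(0) spaces are studied in [Sta].
- Harmonic maps into buildings and related complexes are regular outside codimension two [GS, DM].
- The singular set of a stationary integral varifold in Euclidean space has recently been shown to have dimension at most $m-1$ [O1, O2].

The last result does not apply here. A minimiser in a complex need not be stationary after the complex is embedded in a Euclidean space, nor after projection to a cell.

## 1.2. The main results: Theorems A, B and C

A *Euclidean polyhedral complex* $\mathcal X$ is a locally finite complex of Euclidean simplices, glued by isometries of faces and given its length metric. A *polyhedral cone* $\mathcal C$ is a finite complex of simplicial Euclidean cones with a common vertex $o$. Its link has diameter $\infty$ if it is disconnected, and $0$ if it is empty. We identify $\mathbb R^\ell$ with the *axis* $\mathbb R^\ell\times\{o\}$ of $\mathbb R^\ell\times\mathcal C$.

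Currents and mass are those of [AK], and $m\ge2$ throughout. A locally integral $m$-current $T$ without boundary in an open set $U$ is *minimising* in $U$ if adding an integral cycle with compact support in $U$ does not decrease its mass. It is *locally minimising* if this holds in a neighbourhood of each point.

**Theorem A.** *Let $T$ be a locally minimising $m$-current in an open subset of a Euclidean polyhedral complex $\mathcal X$. There is a relatively closed set $\Sigma\subset\operatorname{spt}T$ with $\dim_{\mathcal H}\Sigma\le m-1$ such that, near each point of $\operatorname{spt}T\setminus\Sigma$, the current $T$ is an integer multiple of an embedded real analytic minimal submanifold of one open cell.*

A face across which $\mathcal X$ is flat should not count as singular. So call $X\in\operatorname{spt}T$ *regular* if a neighbourhood of $X$ is isometric to a neighbourhood of the origin in some $\mathbb R^\ell\times\mathcal C$, in such a way that $T$ becomes an integer multiple of an embedded real analytic minimal submanifold of the axis. The other points of $\operatorname{spt}T$ form the relatively closed set $\operatorname{sing}T$.

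**Theorem B.** *If in addition $\mathcal X$ has non-negative curvature in the sense of Alexandrov, then $\dim_{\mathcal H}\operatorname{sing}T\le m-2$.*

This covers, for example, boundaries of convex polytopes and flat orbifolds. Both theorems follow from the next one.

**Theorem C.** *Let $T$ be a minimising $m$-current in an open subset of $Y=\mathbb R^\ell\times\mathcal C$. Let $\Sigma$ be the set of points of $\operatorname{spt}T\cap\mathbb R^\ell$ near which $T$ is not an integer multiple of an embedded real analytic minimal submanifold of $\mathbb R^\ell$. Then:*

*(i) $\dim_{\mathcal H}\Sigma\le m-1$;*

*(ii) if the link of $\mathcal C$ has diameter less than $\pi$, then $\dim_{\mathcal H}\Sigma\le m-2$.*

**Remark (Sharpness):** Let $\mathcal C$ be a tripod with outward oriented legs $e_1,e_2,e_3$, and let $T=[\![\mathbb R^{m-1}]\!]\times(2e_1-e_2-e_3)$ in $\mathbb R^{m-1}\times\mathcal C$. Then $T$ is calibrated by $dx\wedge df$, where $f=|w|$ on $e_1$ and $f=-|w|$ on $e_2,e_3$. Its singular set is $\mathbb R^{m-1}$. So Theorem A is sharp, even in a Euclidean building. Products of singular complex curves with $\mathbb R^{m-2}$ show that Theorem B is sharp.

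## 1.3. A brief discussion of the proof of Theorem C

The points that matter are those with a tangent cone $Q[\![P]\!]$, where $P$ is a plane in the axis. We measure the height of $T$ from a minimal graph in the axis and proceed in three steps.

First we need an estimate with a superlinear error, of the kind that Almgren's strong approximation theorem provides in a smooth space. The linear theory behind that theorem is not available for our targets. We prove the estimate directly for the current by a Gehring-type argument, which uses only that $Y$ is a Lipschitz retract of a Euclidean space. For functions, arguments of this type go back to [GG], and [DS2] uses one in the linear theory.

Next we show that the height satisfies a doubling condition. We do not build a centre manifold. Instead we correct the minimal graph repeatedly, in radial steps whose relative size is a negative power of the logarithm of the initial excess, or larger. Each correction changes the frequency by a summable amount. Correcting a minimal graph by a Jacobi field and then by a nonlinear term is an idea of [BDF], developed further in [O1]. Frequency functions relative to planes were used in [KW]. The frequency function itself is Almgren's, and the polynomial weights are taken from [Kuk].

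Finally we blow up. As in [MW], the blow-ups are studied through a short list of properties, and their frequency is shown to be monotone using the two first variation relations. As in [HS, O2], we record the limiting energy as a measure, so that strong convergence is never needed.

## 1.4. Notation and definitions

- $\mathbf B_r(X)$ and $B_r(x)$ are open balls in $Y$ and in $\mathbb R^m$. The centre is omitted when it is the origin.
- For $X$ in the axis, $T_{X,r}$ is the image of $T$ under $X'\mapsto (X'-X)/r$.
- The *cells* of $Y$ are the products of $\mathbb R^\ell$ with the relatively open cones of $\mathcal C$. Lengths and inner products are taken in the relevant cell unless we say "Euclidean".
- $\mathcal A_Q(Z)$ is the space of unordered $Q$-tuples in $Z$, with its usual metric $\mathcal G$. The current carried by the graph of a Lipschitz $Q$-valued map $f$ is $\mathbf G_f$.
- The constants $C,c$ and the exponents $K$ are positive and depend only on $m,\ell,\mathcal C,Q$. They may change from line to line.

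# Part 2. Previously known results, and the reduction to Theorem C

## 2.1. Minimisers in $\mathbb R^\ell\times\mathcal C$

Send the unit generators of the rays of $\mathcal C$ to the standard basis of $\mathbb R^b$. This realises $\mathcal C$, by a bi-Lipschitz map, as a union of faces of an orthant. Its trace on the unit sphere is a Lipschitz neighbourhood retract. Cutting off such a retraction and extending it homogeneously gives a positively $1$-homogeneous Lipschitz retraction $\mathbf r:\mathbb R^b\to\mathcal C$.

Integral currents in $Y$ are then Federer–Fleming currents in $\mathbb R^{\ell+b}$ supported in $Y$. Almost every tangent plane is tangent to the cell containing its base point. Mass is computed cell by cell, and it is lower semicontinuous [AK].

The retraction transfers Euclidean fillings, and with them the isoperimetric inequality, to $Y$. Also, the first variation of a minimiser vanishes for deformations that preserve each cell, such as radial deformations about a point of the axis. These are the only inputs to the usual proofs [Sim1] of the following facts.

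**(F1)** $\|T\|(\mathbf B_r(X))\ge cr^m$ for $X\in\operatorname{spt}T$, if $T$ is minimising in $\mathbf B_{Cr}(X)$.

**(F2)** Minimisers with locally bounded masses subconverge to a minimiser. Their mass measures and supports converge as well.

**(F3)** For $X\in\mathbb R^\ell$, the ratio $r^{-m}\|T\|(\mathbf B_r(X))$ is non-decreasing in $r$. It is constant only if $T$ is a cone with vertex $X$. Hence densities $\Theta_T(X)$ and tangent cones exist on the axis, and the density is upper semicontinuous there under convergence.

**(F4)** For a non-zero minimising cone $T$, the set $S(T)=\{X\in\mathbb R^\ell:\Theta_T(X)\ge\Theta_T(0)\}$ is a subspace along which $T$ is translation invariant. If $\dim S(T)\ge m$, then $T=Q[\![P]\!]$ for a positive integer $Q$ and an oriented plane $P\subset\mathbb R^\ell$. We call such a cone *planar*.

If the link of $\mathcal C$ has diameter less than $\pi$, the law of cosines gives $\beta\in[0,1)$ such that
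$$d\big((y,w),(y',w')\big)^2\le|y-y'|^2+|w|^2+|w'|^2+2\beta|w||w'|. \tag{2.1}$$

**Lemma 2.1.** *If the link has diameter less than $\pi$, no non-zero minimising cone has $\dim S(T)=m-1$.*

*Proof.* Such a cone is $[\![S(T)]\!]\times T_1$, where $T_1$ is a minimising sum of rays without boundary. The unit points on an incoming and an outgoing ray must be at distance $2$, since otherwise a shortcut saves length. By (2.1) they are antipodal points of the axis. So $T_1$ is a multiple of a line in the axis, and $\dim S(T)=m$. $\square$

## 2.2. Multi-valued functions and Lipschitz approximation

There are a bi-Lipschitz embedding $\boldsymbol\xi$ of $\mathcal A_Q(\mathbb R^n)$ into a Euclidean space and a Lipschitz retraction $\boldsymbol\rho$ onto its image [DS1, Theorem 2.1].

Let $S$ be an integer rectifiable current in $B_{4s}\times\mathbb R^n$ with bounded support and no boundary, whose projection is $Q[\![B_{4s}]\!]$. Its *excess measure* is $\mathbf e(A)=\|S\|(A\times\mathbb R^n)-Q|A|$, with Euclidean mass. Let $\mathcal M(z)=\sup_{r>0}\mathbf e(B_r(z))/|B_r|$. The next result needs no minimality.

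**Proposition 2.2** ([DS2, Proposition 2.2]). *If $16^m\mathbf e(B_{4s})/|B_{4s}|<\lambda<1$, there are a map $f:B_{3s}\to\mathcal A_Q(\mathbb R^n)$ and a set $\mathcal K\supset B_{3s}\cap\{\mathcal M<2^{-m}\lambda\}$ such that $\operatorname{Lip}f\le C\lambda^{1/2}$, $S=\mathbf G_f$ over $\mathcal K$, and*
$$|B_{3s}\setminus\mathcal K|\le C\lambda^{-1}\mathbf e(B_{4s}\cap\{\mathcal M>4^{-m}\lambda\}).$$

Suppose the fibres of $\operatorname{spt}S$ lie in $Z=\mathbb R^k\times\mathcal C\subset\mathbb R^n$ and have norm at most $h$. We then project the values of $f$ onto a ball of radius $Ch$ and apply $\mathbf r$. So we may, and always do, assume that $f$ takes values in $\mathcal A_Q(Z)$ and that $|f|\le Ch$.

## 2.3. Dimension reduction

The argument of [Sim2, Section 3.4] gives Almgren's stratification principle in the following form.

**Proposition 2.3.** *Let $A\subset\mathbb R^N$ and $f:A\to\mathbb R$. Suppose that for every $x\in A$, every sequence $r_i\downarrow0$ has a subsequence for which there is a subspace $S$, with $\dim S\le d$, having this property. Whenever, along a further subsequence, $x+r_ie_i\in A$, $e_i\to e$ and $\liminf f(x+r_ie_i)\ge f(x)$, we have $e\in S$. Then $\dim_{\mathcal H}A\le d$.*

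## 2.4. Theorems A and B follow from Theorem C

Near a point of an $\ell$-dimensional open cell, $\mathcal X$ is isometric to some $\mathbb R^\ell\times\mathcal C$, with the cell corresponding to the axis. Countably many such charts have axes covering $\mathcal X$. So Theorem C(i) gives Theorem A.

Suppose $\mathcal X$ is non-negatively curved. By the splitting theorem [BBI, Theorem 10.5.1], each local cone is $\mathbb R^{\ell'}\times\mathcal C'$, where $\mathcal C'$ contains no line. The $\mathbb R^{\ell'}$ coordinates are affine along geodesics, hence linear on each cell. So their common zero set $\mathcal C'$ is a polyhedral cone, after subdivision. Its link is compact and has diameter less than $\pi$, because $\mathcal C'$ contains no line. The new axis contains the old one, so Theorem C(ii) gives Theorem B. $\square$

# Part 3. Proof of Theorem C

Until Section 3.8 we fix $Q\ge1$ and assume $\ell=m+k$ with $k\ge0$. Points of $Y$ are written $(x,y,w)\in\mathbb R^m\times\mathbb R^k\times\mathcal C$. We put $P=\mathbb R^m\times\{0\}$ and $Z=\mathbb R^k\times\mathcal C\subset\mathbb R^n$.

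## 3.1. Excess relative to a minimal graph

Call $T$ *$\varepsilon$-flat* if:

- it is minimising in $\mathbf B_{30}$, and $0\in\operatorname{spt}T$;
- $|y|+|w|\le\varepsilon$ on $\operatorname{spt}T\cap\mathbf B_{30}$;
- the part of $T$ in $\mathbf B_{30}$ over $B_{20}$ projects to $Q[\![B_{20}]\!]$ and has mass at most $Q|B_{20}|+\varepsilon$.

By (F2), minimisers through $0$ that converge to $Q[\![P]\!]$ are eventually $\varepsilon$-flat. From now on $T$ is $\varepsilon$-flat with $\varepsilon$ small.

A *reference* is a map $\varphi:\overline B_{10}\to\mathbb R^k$ with $\|\varphi\|:=\|\varphi\|_{C^{6,1/2}}\le\eta$, where $\eta$ is a small fixed constant. Let $z=z_\varphi(x)$ be geodesic normal coordinates on its graph, centred over $x=0$. Put
$$u=(v,w),\qquad v=(I+D\varphi D\varphi^{T})^{-1/2}(y-\varphi(x)).$$
Then $(z,u)$ are coordinates with $u\in Z$, and $|u|$ is comparable to the distance from the graph.

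For $r\le6$, let $U_\varphi(r)=\{x:|z|<r\}$, and let $\Omega_\varphi(r)$ be the part of $\mathbf B_{30}$ over it. Let $\mu$ and $\xi$ be the Euclidean mass measure and unit orientation of $T$ in the coordinates $(z,u)$. Set $\theta=|\xi-e_1\wedge\dots\wedge e_m|$. The measures $\mu$ and $\|T\|$ are comparable, and the excess measure is $\mathbf e=z_\#(\frac12\theta^2\mu)$. Define
$$W(\varphi,R)=R^{-m}\int_{\Omega_\varphi(R)}\big(R^{-2}|u|^2+\theta^2\big)\,d\|T\|,\qquad H_\varphi(r)=\int(r^2-|z|^2)_+^2\,|u|^2\,d\|T\| .$$

Suppose $\varphi$ solves the minimal surface system in $U_\varphi(R)$, where $R\le5$. We then say that $\varphi$ is *minimal up to $R$*. We subtract a null Lagrangian from the mass, as follows.

Let $\omega_0$ be the $m$-form dual to the unit tangent $m$-vector of the graph over $x$. In the coordinates $x$ and $\tilde y=y-\varphi(x)$, write $\omega_0=\sum_j\omega^j$, where $\omega^j$ has $j$ factors $d\tilde y$. The coefficients depend only on $x$. The form $\omega^0$ is closed, and $d\omega^1=0$ is exactly the minimal surface system. Let $\iota$ be contraction with $\tilde y\cdot\partial_{\tilde y}$. By Cartan's formula,
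$$\omega:=\omega^0+\omega^1+\sum_{j\ge2}j^{-1}d\iota\omega^j=\omega_0-\sum_{j\ge2}j^{-1}\iota\,d\omega^j .$$
This form is closed over $U_\varphi(R)$. Hence $T$ also minimises
$$\mathcal F(S)=\mathbf M(S)-S(\omega)$$
among competitors that differ from it only there. Each term of $\omega-\omega_0$ contains a factor $\tilde y$, a factor $d\tilde y$ and a second derivative of $\varphi$.

Rescale $(z,u)$ so that $R=1$, and put $\varkappa=R\|\varphi\|$. On a unit $m$-vector, $1-\omega_0$ is half the squared distance to the tangent $m$-vector of the graph. So, where $|u|\le1$, the integrand $F$ of $\mathcal F$ satisfies
$$c\theta^2-C\varkappa^2|u|^2\le F\le C(\theta^2+\varkappa^2|u|^2). \tag{3.1}$$
On a sheet with bounded slope $p=(p_1,\dots,p_m)=D_zu$, the integrand with respect to $dz$ is
$$\tfrac12q+O\big((|u|+|p|)^3\big),\qquad q=a^{ij}p_i\cdot p_j+2b^iv\cdot p_i+b^0v\cdot v. \tag{3.2}$$
Here $a^{ij}=Jg^{ij}$, where $g$ is the metric of the graph and $J=\sqrt{\det g}$. The $b$'s are $k\times k$ matrices depending on $z$. The functions $a-I$, $J-1$, $b^i$, $b^0$ are $O(\varkappa)$ in $C^1$. The remainder has cubic $z$-derivatives and quadratic $(u,p)$-derivatives. By Gauss's lemma,
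$$a^{ij}z_j=Jz_i. \tag{3.3}$$

**Lemma 3.1 (Comparison).** *In these rescaled coordinates, let $B'\subset B''\Subset B_1$ be concentric balls. Let $\mathsf A=B''\setminus B'$ have width $d$. Suppose $|u|\le h$ on $\operatorname{spt}T$ over $B''$, with $h$ small. Let $f,f':B''\to\mathcal A_Q(Z)$ be $C$-Lipschitz and bounded by $Ch$, with $\mathcal G(f,f')\le d$ on $\mathsf A$. Let $\mathfrak b$ be the mass of $T-\mathbf G_f$ over $\mathsf A$. Then*
$$\begin{aligned}\mathcal F(T\text{ over }B')\le{}&\mathcal F(\mathbf G_{f'}\text{ over }B')+C\int_{\mathsf A}\Big(|Df|^2+|Df'|^2+\frac{\mathcal G(f,f')^2}{d^2}+\varkappa^2(|f|^2+|f'|^2)\Big)\\&+C\varkappa^2\int_{\{z\in\mathsf A\}}|u|^2\,d\|T\|+C(\mathfrak b/d)^{m/(m-1)} .\end{aligned}$$

*Proof.* Take a cut-off $\chi$ that is $1$ on $B'$ and $0$ on the outer half of $\mathsf A$, with $|D\chi|\le C/d$. Let $f''$ be obtained by applying $\mathbf r$ to the $\mathcal C$-components of $\boldsymbol\xi^{-1}\boldsymbol\rho(\chi\boldsymbol\xi f'+(1-\chi)\boldsymbol\xi f)$. It takes values in $\mathcal A_Q(Z)$, and
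$$|Df''|\le C(|Df|+|Df'|+\mathcal G(f,f')/d)\le C,\qquad |f''|\le C(|f|+|f'|).$$

Choose a sphere in the outer half of $\mathsf A$ over which the slice of $T-\mathbf G_f$ has mass at most $C\mathfrak b/d$. This slice is a cycle. Fill it using the Euclidean isoperimetric inequality. Project the filling onto the product of the enclosed ball with a ball of radius $Ch$, and apply $\mathbf r$. The resulting filling lies in $Y$ and has mass at most $C(\mathfrak b/d)^{m/(m-1)}$.

Its sum with $\mathbf G_{f''}$ is a competitor for $T$ over the enclosed ball. Now apply (3.1) over $\mathsf A$. $\square$

## 3.2. Higher integrability of the tilt

Call $(\varphi,R,\delta)$ *admissible* if $\varphi$ is minimal up to $R\le5$, $0<\delta\le\frac12$, and
$$W:=W(\varphi,R)\le\varepsilon_0\delta^{K_0}.$$
The constant $\varepsilon_0$ is small and $K_0$ is large. Both are fixed by the proofs in Sections 3.2–3.4.

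**Proposition 3.2.** *There is $\gamma\in(0,\frac1{m+2}]$ such that the following hold for admissible $(\varphi,R,\delta)$.*

*(a) $|u|\le CRW^{1/(m+2)}$ on $\operatorname{spt}T\cap\Omega_\varphi((1-\delta/4)R)$.*

*(b) $R^{-m}\int_{\Omega_\varphi((1-\delta)R)}(|u|/R+\theta)^3\,d\|T\|\le CW^{1+\gamma}$.*

*(c) If $\delta=1/16$, there is a $C$-Lipschitz map $f:B_{2R/3}\to\mathcal A_Q(Z)$, with $|f|\le CRW^{1/(m+2)}$, such that $T=\mathbf G_f$ outside a set of values of $z$ over which both currents have mass at most $CR^mW^{1+\gamma}$.*

*Proof.* Rescale so that $R=1$, and assume $W>0$. If a point of the support has $|z|<1-\delta/4$ and $|u|=t$, then (F1) gives $W\ge ct^2\min(t,\delta)^m$. This proves (a).

Put $\lambda_0=W^{1/(m+2)}$ and $h=C\lambda_0$. Let $\mathcal M$ be the maximal function of the restriction of $\mathbf e$ to $B_1$.

Let $\lambda\in[\lambda_0,\lambda_0^{1/2}]$, and let $z_0\in B_{1-\delta/2}$ satisfy $\mathcal M(z_0)>\lambda$. Let $s$ be the supremum of the radii $r$ with $\mathbf e(B_r(z_0))>\lambda|B_r|$. Then $s\le C\lambda_0$. With all balls now centred at $z_0$,
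$$\mathbf e(B_s)\ge\lambda|B_s|,\qquad \mathbf e(B_r)\le\lambda|B_r|\quad\text{for } r>s. \tag{3.4}$$

*Claim: there are constants $A>4^m$ and $\kappa>0$ such that $G=B_{3s}\cap\{\mathcal M\le A\lambda\}$ satisfies $\mathbf e(G)\ge\kappa\lambda s^m$.*

Suppose that $\mathbf e(G)<\kappa\lambda s^m$. Apply Proposition 2.2 in $B_{4s}$ with threshold $1/2$. For small $W$ we have $G\subset\mathcal K$. On $\mathcal K$ we have $|Df|^2dz\le C\,d\mathbf e$, and $|B_{3s}\setminus\mathcal K|\le C\lambda s^m$. Hence
$$\int_{B_{3s}}|Df|^2+\mathbf M(T-\mathbf G_f\text{ over }B_{3s})\le C\lambda s^m,\qquad\int_G|Df|^2\le C\kappa\lambda s^m .$$

By (3.4), at a point of $B_{3s}$ only radii less than $s$ can make $\mathcal M$ exceed $A\lambda$. The weak type inequality therefore gives $|B_{3s}\setminus G|\le Cs^m/A$.

Apply Hölder's inequality separately on $G$ and on $B_{3s}\setminus G$, with exponent $2m/(m+2)$. Then apply the Sobolev–Poincaré inequality to $\boldsymbol\xi f$. This gives a constant map $f'$, equal to one of the values of $f$, with
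$$\int_{B_{3s}}\mathcal G(f,f')^2\le C\Big(\int_{B_{3s}}|Df|^{\frac{2m}{m+2}}\Big)^{\frac{m+2}m}\le C(\kappa+A^{-2/m})\lambda s^{m+2}.$$
Since $f$ is Lipschitz, $\mathcal G(f,f')\le C\lambda^{1/(m+2)}s$ on $B_{2s}$.

Divide $B_{2s}\setminus B_s$ into $N$ annuli of width $s/N$. On one of them, $\int|Df|^2\le C\lambda s^m/N$. If $W$ is small in terms of $N$, Lemma 3.1 applies on this annulus. With (3.1) and (3.4) it gives
$$1\le C\Big(\frac1N+N^2(\kappa+A^{-2/m})+\frac{h^2}\lambda+N^{\frac m{m-1}}\lambda^{\frac1{m-1}}\Big).$$
Choose $N$ first, then $\kappa$ and $A$, and then $\varepsilon_0$. Since $h^2/\lambda\le C\lambda_0$, the right side is less than $1$. This proves the claim.

Let $D(\lambda,r)=\mathbf e(B_r(0)\cap\{\mathcal M>\lambda\})$, for $r\le1-\delta/2$. Choose a disjoint family of the balls $B_{3s}(z_0)$ such that the balls $B_{15s}(z_0)$ cover $B_r(0)\cap\{\mathcal M>\lambda\}$. On each $B_{3s}(z_0)$ we have $\mathcal M>5^{-m}\lambda$. By (3.4) and the claim,
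$$D(A\lambda,r)\le D(\lambda,r)\le C\big(D(5^{-m}\lambda,r+C\lambda_0)-D(A\lambda,r)\big).$$
So $D(A\lambda,r)\le\vartheta D(5^{-m}\lambda,r+C\lambda_0)$ for a constant $\vartheta<1$.

We iterate this from the level $\lambda_0^{1/2}$ down to the level $\lambda_0$. The number of steps is comparable to $\log(1/\lambda_0)$, so by admissibility the radius grows by less than $\delta/2$. Hence
$$D(\lambda_0^{1/2},1-\delta)\le CW^{1+\gamma}. \tag{3.5}$$

Proposition 2.2, used on balls of radius comparable to $\delta$ with threshold $2^{m+1}\lambda_0^{1/2}$, shows that $\theta\le C\lambda_0^{1/4}$ almost everywhere over $B_{1-\delta}\cap\{\mathcal M\le\lambda_0^{1/2}\}$. With (a) and (3.5) this proves (b), after decreasing $\gamma$. Part (c) follows from (3.5) and Proposition 2.2 in $B_{15/16}$ with threshold $1/2$. $\square$

## 3.3. Variational identities and a frequency estimate

Let $(\varphi,R,\delta)$ be admissible, and rescale so that $R=1$. Let $\sigma$ be the restriction of $\langle dz,\xi\rangle\mu$ to $\{\theta<1/2\}$. Integration against $\sigma$ is integration in $z$ of a sum over sheets. Put $V^i=\frac12\partial q/\partial p_i=a^{ij}p_j+b^iv$.

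For a function $\zeta$ and a vector field $\psi$, both in $C^1_c(B_{1-\delta})$, we have
$$\int\big(|u|^2\operatorname{div}\psi+2\psi^ju\cdot p_j\big)\,d\sigma=O(W^{1+\gamma}\|\psi\|_{C^1}), \tag{3.6}$$
$$\int\big(\zeta q+D_i\zeta\,u\cdot V^i\big)\,d\sigma=O(W^{1+\gamma}\|\zeta\|_{C^1}), \tag{3.7}$$
$$\int\big(q\operatorname{div}\psi+\psi\cdot\partial_zq-2D_i\psi^j\,V^i\cdot p_j\big)\,d\sigma=O(W^{1+\gamma}\|\psi\|_{C^1}). \tag{3.8}$$

The first is $\partial T=0$ applied to the Lipschitz form $|u|^2\iota_\psi dz$. The other two are the first variations of $\mathcal F$ under $u\mapsto(1+t\zeta)u$ and under $z\mapsto z+t\psi$. These deformations preserve every cell. The set $\{\theta\ge1/2\}$ and the remainder in (3.2) contribute errors that Proposition 3.2(b) controls.

Take $\zeta$ in (3.7) to be the square of a cut-off. In the original scale this gives, for $R/2\le r<r'\le(1-\delta)R$,
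$$W(\varphi,r)\le C\Big(\frac R{r'-r}\Big)^4R^{-m-6}H_\varphi(r')+\frac{CR}{r'-r}W^{1+\gamma}. \tag{3.9}$$

Write $H=H_\varphi$ and $N(r)=rH'(r)/H(r)\ge0$.

**Lemma 3.3 (Frequency estimate).** *Let $(\varphi,R,\delta)$ be admissible, and let $R/16\le r_1\le r_2\le(1-\delta)R$. If*
$$\epsilon:=W^{2+\gamma}\big(R^{-m-6}H(r_1)\big)^{-2}\le\varepsilon_0,$$
*then*
$$N(r_1)\le N(r_2)+C(R+\epsilon)\big(1+N(r_2)\log(r_2/r_1)\big).$$

*Proof.* Rescale so that $R=1$, and let $r\in[r_1,r_2]$. Put $f=(r^2-|z|^2)_+$ and $\mathcal E=W^{1+\gamma}$. By (3.3), $z_iV^i=Jz^jp_j+\mathsf b$, where $|\mathsf b|\le C\varkappa|u|$. Define
$$\varpi=z^jp_j+\frac{\mathsf b}{2J},\qquad G=\int f^3q\,d\sigma,\qquad B=\int f^2\,u\cdot\varpi\,J\,d\sigma .$$
On $\{\theta<1/2\}$ we have $d\|T\|=(1+O(\theta+|u|))J\,d\sigma$. So replacing $\|T\|$ by $J\sigma$ in $H$ or $H'$ costs $O(\mathcal E)$.

Use $r^2=f+|z|^2$ on the support of $f$. Apply (3.6) with $\psi=f^2Jz$, (3.7) with $\zeta=f^3$, and (3.8) with $\psi=f^3z$. This gives
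$$\begin{aligned}rH'&=(m+4)H+2B+O(\varkappa H+\mathcal E),\\G&=6B+O(\varkappa H+\mathcal E),\\rG'&=(m+4)G+12\int f^2|\varpi|^2J\,d\sigma+O\big(\varkappa(|G|+H)+\mathcal E\big).\end{aligned}$$
In the last line we used $|p|^2\le Cq+C|u|^2$ and
$$(Jz^jp_j+\mathsf b)\cdot z^lp_l=J|\varpi|^2-|\mathsf b|^2/(4J).$$

Put $\mathcal N=G/(3H)$. Since $H+|G|\le CW$, we have $(1+|\mathcal N|)\mathcal E/H\le C\epsilon$. Thus
$$N=m+4+\mathcal N+O(\varkappa+\epsilon),\qquad 2B/H=\mathcal N+O(\varkappa+\epsilon).$$
By the Cauchy–Schwarz inequality, $\int f^2|\varpi|^2J\,d\sigma\ge B^2/(H+C\mathcal E)$. The terms in $\mathcal N^2$ cancel, leaving
$$r\mathcal N'=\frac{rG'}{3H}-\mathcal NN\ge-C(\varkappa+\epsilon)(1+|\mathcal N|).$$
Since $N\ge0$, the function $\mathcal N$ is bounded below by a constant. Gronwall's inequality finishes the proof, because $\varkappa\le\eta R$ in the original scale. $\square$

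## 3.4. Correcting the reference

Define an $\mathbb R^k$-valued measure on the base by
$$\mathbf m_\varphi(\zeta)=T\big(\zeta(x)\cdot(y-\varphi(x))\,dx\big).$$
It records the sum of the heights in the directions of the axis. Write $\mathbf m(\varphi,R)=|\mathbf m_\varphi|(U_\varphi(R))$. By the Cauchy–Schwarz inequality, $\mathbf m(\varphi,R)\le CW(\varphi,R)^{1/2}$ whenever $W(\varphi,R)\le1$.

**Lemma 3.4.** *Let $\varphi$ be minimal up to $R\le5$, with $\|\varphi\|\le\eta/2$. Let $0<\delta\le\frac12$ and $\tau=\delta R$, and suppose $W=W(\varphi,R)\le\varepsilon_0\tau^{K_0}$. Then there is a reference $\varphi'$, minimal up to $R'=(1-\delta)R$, such that*
$$\|\varphi'-\varphi\|\le C\tau^{-K}\big(\mathbf m(\varphi,R)+W\big),\qquad W(\varphi',R')+\mathbf m(\varphi',R')\le C\tau^{-K}W .$$

*Proof.* If $k=0$ there is nothing to prove. Let $\Phi$ be the area integrand for graphs. Put
$$\mathcal H(\varphi)=\operatorname{div}D\Phi(D\varphi),\qquad\mathcal J\zeta=\operatorname{div}\big(D^2\Phi(D\varphi)D\zeta\big).$$
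The operator $\mathcal J$ is symmetric and is a small perturbation of the Laplacian on $B_{10}$. So its Dirichlet inverse $\mathsf G$ is bounded from $H^{-1}$ to $H^1_0$, from $L^\infty$ to $C^1$, and from $C^{4,1/2}$ to $C^{6,1/2}$.

Take the first variation of $T$ under $y\mapsto y+t\zeta(x)$, with $\zeta\in C^2_c(U_\varphi(R))$, and expand it in the slope of $(y-\varphi,w)$. The constant term is $Q\int D\Phi(D\varphi)\cdot D\zeta=0$. The linear term does not involve $w$, and it equals $-\mathbf m_\varphi(\mathcal J\zeta)$ because $\partial T=0$. The remainder is quadratic in the tilt. Hence
$$|\mathbf m_\varphi(\mathcal J\zeta)|\le CW\|D\zeta\|_\infty .$$

Let $U_i=U_\varphi(R-i\tau/8)$ and $\mathbf m=\mathbf m(\varphi,R)$. Choose smooth cut-offs $\chi_i$, supported in $U_{i-1}$ and equal to $1$ on $U_i$, whose derivatives are bounded by powers of $\tau^{-1}$. For $g\in C^1_c(U_2)$,
$$\mathbf m_\varphi(g)=\mathbf m_\varphi\big(\mathcal J(\chi_1\mathsf Gg)\big)+\mathsf L(g),\qquad\mathsf L(g)=-\mathbf m_\varphi\big([\mathcal J,\chi_1]\mathsf Gg\big).$$
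The first term is at most $C\tau^{-1}W\|g\|_\infty$ in absolute value.

Near the support of $D\chi_1$, the map $\mathsf Gg$ solves the homogeneous system. Interior estimates therefore give $|\mathsf L(g)|\le C\tau^{-K}\mathbf m\|g\|_{H^{-1}}$. So $\mathsf L(g)=Q\int\mathsf v\cdot g$ for some $\mathsf v$ with $\|\mathsf v\|_{H^1}\le C\tau^{-K}\mathbf m$. It follows that
$$|\mathbf m_\varphi-Q\mathsf v\,dx|(U_2)\le C\tau^{-1}W. \tag{3.10}$$

If $\zeta\in C_c^\infty(U_2)$, then $\mathsf G\mathcal J\zeta=\zeta$, so $\mathsf L(\mathcal J\zeta)=0$. Thus $\mathcal J\mathsf v=0$ in $U_2$. By the Schauder estimates, $\|\chi_4\mathsf v\|\le C\tau^{-K}\mathbf m$.

Put $\varphi_1=\varphi+\chi_4\mathsf v$. On $U_4$ both $\mathcal H(\varphi)$ and $\mathcal J\mathsf v$ vanish. So
$$\|\chi_5\mathcal H(\varphi_1)\|_{C^{4,1/2}}\le C\tau^{-K}\mathbf m^2\le C\tau^{-K}W.$$
The inverse function theorem gives $\varphi'$, with the boundary values of $\varphi_1$, such that
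$$\mathcal H(\varphi')=(1-\chi_5)\mathcal H(\varphi_1),\qquad\|\varphi'-\varphi_1\|\le C\tau^{-K}W.$$

This proves the first estimate. If $K_0$ is large, it also shows that $\varphi'$ is a reference and that $U_{\varphi'}(R')\subset U_5$. Hence $\varphi'$ is minimal up to $R'$.

Since $\mathbf m_{\varphi'}=\mathbf m_\varphi-Q(\varphi'-\varphi)\,dx$, (3.10) bounds $\mathbf m(\varphi',R')$. Finally $|u'|+\theta'\le C(|u|+\theta+\|\varphi'-\varphi\|)$, which bounds $W(\varphi',R')$. $\square$

We also need an excess that does not depend on a reference. Let $\mathfrak G_r$ be the family of graphs in $\mathbb R^\ell$, over arbitrary $m$-planes, of entire maps $f$ with $|Df|\le1/10$ and $\operatorname{Lip}Df\le1/r$. Put
$$E(r)=E_T(r)=\inf_{\Gamma\in\mathfrak G_r}r^{-m-2}\int_{\mathbf B_r}\operatorname{dist}^2(X,\Gamma)\,d\|T\| .$$
This is invariant under rescaling and under rotations of the axis. It has the following properties.

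**(E1)** $E(r)\le(r'/r)^{m+2}E(r')$ for $r\le r'$.

**(E2)** $E(r)\le Cr^{-m-6}H_\varphi(2r)$ for every reference $\varphi$ and every $r\le2$. To see this, cut off $\varphi$ and use its graph.

**(E3)** If minimisers $T_i$ through $0$ converge to $T$ and $E_{T_i}(1)\to0$, then near $0$ the current $T$ is a multiple of an analytic minimal submanifold of the axis. Indeed, by the Arzelà–Ascoli theorem its support in $\mathbf B_1$ lies in a member of $\mathfrak G_1$. The constancy theorem and elliptic regularity then apply. In particular, $E(r)>0$ for all $r$ if $0\in\Sigma$.

**Lemma 3.5.** *If $(\varphi,R,\delta)$ is admissible, then*
$$H_\varphi((1-\delta)R)\le CR^{m+6}E(2R)+CW^\gamma\big(W+\mathbf m(\varphi,R)\big).$$

*Proof.* We may assume that $E(2R)$ is below a small constant, since otherwise the bound is trivial. Take $\Gamma\in\mathfrak G_{2R}$ nearly attaining it.

By (F1), $\operatorname{spt}T\cap\mathbf B_R$ lies within a small multiple of $R$ from $\Gamma$. By Proposition 3.2(a), the support over $B_{R/3}$ is similarly close to $P$, and it projects onto $B_{R/3}$. So $P$ makes an angle less than $1/8$ with the plane over which $\Gamma$ is given. Hence $\Gamma$ is the graph over $P$ of a $1$-Lipschitz map $g$, and
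$$|y-g(x)|^2+|w|^2\le2\operatorname{dist}^2(X,\Gamma).$$

Let $U=U_\varphi((1-\delta)R)$. Over $U$, the support lies in $\mathbf B_{2R}$ and satisfies $|y-\varphi|\le h:=CW^\gamma$. Replace $g-\varphi$ by its projection onto the ball of radius $h$. This does not increase $|y-g|$ on the support over $U$. Expanding the square gives
$$\begin{aligned}T(1_U|y-g|^2dx)&=T(1_U|y-\varphi|^2dx)+Q\int_U|\varphi-g|^2+2\mathbf m_\varphi(1_U(\varphi-g))\\&\ge T(1_U|y-\varphi|^2dx)-2h\,\mathbf m(\varphi,R).\end{aligned}$$
The left side is at most $\int_{\{x\in U\}}|y-g|^2\,d\|T\|$. Also $\langle dx,\vec T\rangle\ge1/2$ over $U$, except on a set of mass at most $CW$. Therefore
$$\int_{\{x\in U\}}|u|^2\,d\|T\|\le CR^{m+2}E(2R)+Ch\,\mathbf m(\varphi,R)+Ch^2W .$$
The lemma follows. $\square$

## 3.5. A doubling estimate

In this section we assume $0\in\Sigma$. The first lemma finds a reference for which the height does not concentrate in a thin outer shell.

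**Lemma 3.6.** *Let $\varphi_0$ be minimal up to $R_0\in\{4,5\}$, with $\|\varphi_0\|\le\eta/8$ and with $W_0=W(\varphi_0,R_0)$ sufficiently small. Then there are an integer $j\ge0$, a number $W_*$ with*
$$cE(1)\le W_*\le2^{-j}W_0,$$
*and a reference $\varphi$, minimal up to some $R\in[0.92R_0,R_0]$, such that $\|\varphi-\varphi_0\|\le CW_0^{1/2}$ and, with $\lambda=\frac1{200}(j+1)^{-2}$,*
$$W(\varphi,R)+\mathbf m(\varphi,R)\le\lambda^{-K}W_*,\qquad W_*\le\lambda^{-K}H_\varphi(e^{-2\lambda}R). \tag{3.11}$$

**Remark:** For fixed $K,\gamma'>0$, the quantity $\lambda^{-K}W_*^{\gamma'}$ tends to $0$ with $W_0$, uniformly in $j$. We use this repeatedly.

*Proof.* Put $\lambda_j=\frac1{200}(j+1)^{-2}$ and $R_{j+1}=e^{-10\lambda_j}R_j$. All these radii exceed $0.92R_0$.

Given $\varphi_j$, put $W_j=W(\varphi_j,R_j)$, and let $\varphi_{j+1}$ be given by Lemma 3.4 with $R'=e^{-\lambda_j}R_j$. Stop at the first $j$ with $W_{j+1}>W_j/2$. Until then $W_j\le2^{-j}W_0$. So the smallness hypotheses hold at each step, and the corrections have total norm at most $CW_0^{1/2}$.

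If the process never stopped, the $\varphi_j$ would converge to a minimal graph containing $\operatorname{spt}T$ near $0$. This would contradict $0\in\Sigma$.

At the stopping index, put $\varphi=\varphi_{j+1}$, $R=e^{-\lambda_j}R_j$ and $W_*=W_j$. Lemma 3.4 gives the first inequality in (3.11). By (3.9),
$$W_*/2<W_{j+1}\le\lambda^{-K}H_\varphi(e^{-2\lambda}R)+\lambda^{-K}W_*^{1+\gamma},$$
and the last term can be absorbed. Finally $E(1)\le CW_*$, by (E2) applied to $\varphi_j$. $\square$

**Proposition 3.7.** *There are constants $\varepsilon_1>0$ and $K_1$ with the following properties. Let $T$ be $\varepsilon$-flat with $\varepsilon\le\varepsilon_1$, and let $0\in\Sigma$.*

*(a) There is a reference $\varphi$, minimal up to $4$, with*
$$\|\varphi\|\le C\varepsilon^{1/2},\qquad W(\varphi,4)\le CE(16),\qquad\mathbf m(\varphi,4)\le E(16)^{3/4}.$$

*(b) Suppose that $E(16)\le\Lambda E(1)$, and that $E(16^{-l})\le16^{-K_1l}E(1)$ for $l=1,\dots,L$, where $L\ge1$. Put $s=16^{-L}$. Then $E(16s)\le\Lambda'E(s)$, where $\Lambda'$ depends only on $\Lambda,m,\ell,\mathcal C,Q$.*

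Note that $\varepsilon_1$ and $K_1$ do not depend on $\Lambda$.

*Proof of (a).* Apply Lemma 3.6 with $\varphi_0=0$ and $R_0=5$, so that $W_0\le C\varepsilon$. Lemma 3.5 and (3.11) give
$$H_\varphi(e^{-2\lambda}R)\le CE(16)+\lambda^{-K}W_*^{1+\gamma}.$$
By (3.11) and absorption, $W_*\le\lambda^{-K}E(16)$. Hence $\lambda^{-K}W_*^{1+\gamma}\le E(16)$ and $\lambda^{-K}W_*\le E(16)^{3/4}$. Now apply (3.9) with $r=4$ and $r'=e^{-2\lambda}R$.

*Proof of (b).* Apply Lemma 3.6 again, with $R_0=4$, starting from the reference in (a). Then $W_0\le C\Lambda E(1)\le C\Lambda W_*$, so $2^j\le C\Lambda$. Thus $\lambda$ is bounded below in terms of $\Lambda$.

Call the resulting reference $\varphi_0$, and from now on put
$$R_i=e^{-i\lambda}R,\qquad r_i=e^{-\lambda/2}R_i,\qquad\tau_i=\lambda r_i .$$
For all $i$ with $r_i\ge s/4$ we construct a reference $\varphi_i$, minimal up to $R_i$, with $\|\varphi_i\|\le\eta/2$. Write
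$$H_i=H_{\varphi_i},\qquad I_i=H_i(r_i),\qquad t_i=\log\big(H_i(r_i)/H_i(r_{i+1})\big).$$
By (3.11), $t_0\le K\log(1/\lambda)$. The induction hypotheses are
$$t_i\le t_*:=K_2\log(1/\lambda), \tag{3.12}$$
$$W(\varphi_i,R_i)+\mathbf m(\varphi_i,R_i)\le\tau_i^{-K_3}I_i, \tag{3.13}$$
$$I_i\le C_*\lambda^{-K}r_i^{K_1}W_* . \tag{3.14}$$
Put $\epsilon_i=\tau_i^{-K_4}I_i^\gamma$. The constants are chosen in the order $K_2,K_3,K_4,K_1,C_*,\varepsilon_1$. For $i=0$ the hypotheses follow from (3.11).

Take $K_1\gamma\ge K_4+1$. Then (3.14) bounds $\epsilon_i$ by $r_i$ times a constant multiple of $\lambda^{-K}W_*^\gamma$. Since $\sum r_i\le C/\lambda$, the sum $\sum\epsilon_i$ is as small as we wish when $\varepsilon_1$ is small. For $K_4$ large, this implies every smallness condition used below.

*Step 1: the next ratio for the same reference.* Suppose $r\in[r_{i+2},r_{i+1}]$ and $H_i(r)\ge e^{-3t_*}I_i$. By (3.13), the number $\epsilon$ of Lemma 3.3 is at most $\epsilon_i$ on $[r,r_i]$. Apply that lemma to the pairs of radii $(\varrho,e^\lambda\varrho)$, and integrate over $\varrho\in[r,r_{i+1}]$ against $d\varrho/\varrho$. We get
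$$\log\frac{H_i(r_{i+1})}{H_i(r)}\le t_i+C\lambda(r_i+\epsilon_i)(1+t_i). \tag{3.15}$$
Running the same calculation with $\varkappa\le\eta R_i$ in place of $R_i$, as the proof of Lemma 3.3 permits, shows that the constant multiplying $r_i$ is at most $C\eta$. So the right side is less than $2t_*$. By continuity, the assumed lower bound on $H_i$, and with it (3.15), holds down to $r=r_{i+2}$.

*Step 2: changing the reference.* By (3.9) with $r'=r_i$,
$$W(\varphi_i,e^{-\lambda/4}r_i)\le\tau_i^{-K}I_i .$$
Here $K$ is independent of $K_2$ and $K_3$, since the superlinear term is absorbed. Apply Lemma 3.4 between the radii $e^{-\lambda/4}r_i$ and $R_{i+1}$. This gives $\varphi_{i+1}$ with
$$W(\varphi_{i+1},R_{i+1})+\mathbf m(\varphi_{i+1},R_{i+1})\le\tau_i^{-K}I_i,\qquad\|\varphi_{i+1}-\varphi_i\|\le\tau_i^{-K-K_3}I_i . \tag{3.16}$$
The norms of these corrections sum to less than $\eta/4$.

When the reference changes, $(r^2-|z|^2)_+|u|$ changes by at most $C\|\varphi_{i+1}-\varphi_i\|$. By Minkowski's inequality, so does $H(r)^{1/2}$. For $r\in\{r_{i+1},r_{i+2}\}$ we have $H_i(r)\ge e^{-3t_*}I_i$. Hence, for these two radii,
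$$|H_{i+1}(r)/H_i(r)-1|\le\epsilon_i . \tag{3.17}$$

*Step 3: closing the induction.* By (3.15) and (3.17),
$$1+t_{i+1}\le(1+t_i)(1+C\lambda r_i+C\epsilon_i).$$
Since $\sum\lambda r_i\le C$, we get $1+t_{i+1}\le C(1+t_0)$. This fixes $K_2$ and proves (3.12) for $i+1$.

Also, (3.17) gives
$$\tfrac12e^{-t_*}I_i\le I_{i+1}\le(1+\epsilon_i)I_i . \tag{3.18}$$
Together with (3.16), this fixes $K_3$ and proves (3.13) for $i+1$. Lemma 3.5 now applies to $\varphi_{i+1}$, and its error term can be absorbed. So
$$I_{i+1}\le Cr_{i+1}^{m+6}E(2R_{i+1}). \tag{3.19}$$

If $r_{i+1}\ge1/4$, then (3.14) follows from $I_{i+1}\le eI_0\le\lambda^{-K}W_*$, which holds by (3.18) and (3.11). If $s/4\le r_{i+1}<1/4$, then (E1) and the decay hypothesis give
$$E(2R_{i+1})\le C(K_1)\,r_{i+1}^{K_1}E(1).$$
In this case (3.14) follows from (3.19) and $E(1)\le CW_*$. The induction is complete.

*Step 4: conclusion.* Let $i$ be the last index with $r_i\ge32s$, and let $i'$ be the first with $2R_{i'}\le s$. Then $r_{i'}\ge s/4$ and $i'-i\le C/\lambda$. By (E2), (3.18), (3.19) and (E1),
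$$E(16s)\le Cs^{-m-6}I_i\le C(2e^{t_*})^{C/\lambda}s^{-m-6}I_{i'}\le C(2e^{t_*})^{C/\lambda}E(s).$$
The last factor is bounded in terms of $\Lambda$. $\square$

**Corollary 3.8.** *Let $0\in\Sigma$, let $J_i\to\infty$ be integers, and suppose that $T_{0,16^{-J_i}}\to Q[\![P]\!]$. Then $E(16^{1-J_i})/E(16^{-J_i})$ is bounded.*

*Proof.* Write $e_j=E(16^{-j})$, which is positive by (E3). Call $j$ *flat* if $T_{0,16^{-j}}$ is $\varepsilon_1$-flat after a rotation of the axis. Fix $j_*$ so large that $T$ is minimising in $\mathbf B_{30\cdot16^{-j_*}}$. For large $i$, let $j_i\ge j_*$ be the least index such that every index in $[j_i,J_i]$ is flat.

We claim that $e_{j_i-1}/e_{j_i}$ is bounded. This is clear along a subsequence on which $j_i$ is bounded. If $j_i\to\infty$, pass to a subsequence along which $T_{0,16^{-j_i}}$ converges to a tangent cone. This cone has density $Q$, and it is not planar, because $j_i-1$ is not flat. By (E3), $e_{j_i}$ is bounded away from $0$. The numbers $e_j$ are bounded above by (F3). This proves the claim.

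Let $\Lambda\ge16^{K_1}$ bound these ratios. Let $l_i$ be the largest index $l\in[j_i,J_i]$ with $e_{l-1}\le\Lambda e_l$. If $l_i=J_i$ we are done. Otherwise $e_l<16^{-K_1}e_{l-1}$ for $l_i<l\le J_i$, and Proposition 3.7(b) applies at the flat index $l_i$. $\square$

## 3.6. Blow-ups and their zero sets

Consider pairs $(u,\mathbf D)$ on a ball or on $\mathbb R^m$. Here $u\in W^{1,2}_{\rm loc}$ takes values in $\mathcal A_Q(Z)$, and $\mathbf D$ is a Radon measure with values in symmetric $m\times m$ matrices. Put $\nu=|u|^2$ and $V=\frac12D\nu$, and regard both as measures. Let $\mathfrak B$ be the class of pairs with the following properties, for a fixed constant $C$.

**($\mathfrak B1$)** The matrix of measures $\begin{pmatrix}\nu&V^T\\V&\mathbf D\end{pmatrix}$ is positive semidefinite. For each unit vector $e$, the metric derivative of $u$ satisfies $|\partial_eu|^2dx\le\mathbf D(e,e)$.

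**($\mathfrak B2$)** $\Delta\nu=2\operatorname{tr}\mathbf D$ and $\operatorname{div}\big((\operatorname{tr}\mathbf D)I-2\mathbf D\big)=0$.

**($\mathfrak B3$)** The $\mathbb R^k$-components of the $Q$ values of $u$ sum to zero.

**($\mathfrak B4$)** Let $B'\subset B''$ be concentric balls compactly contained in the domain, and let $\mathsf A=B''\setminus B'$ have width $d$. If $g=\sum_j[\![g_j]\!]$ with each $g_j:\mathbb R^m\to Z$ Lipschitz, then
$$\operatorname{tr}\mathbf D(B')\le\int_{B'}|Dg|^2+C\Big(\operatorname{tr}\mathbf D(\overline{\mathsf A})+\int_{\mathsf A}\big(|Dg|^2+d^{-2}\mathcal G(u,g)^2\big)\Big).$$

The class is invariant under translations, dilations and multiplication of $u$ by positive constants, with the corresponding change in $\mathbf D$.

By ($\mathfrak B1$) and ($\mathfrak B2$), local $L^2$ bounds on $u$ give local bounds on $\mathbf D$ and on $\|u\|_{W^{1,2}}$. So a sequence with locally bounded $L^2$ norms subconverges, strongly in $L^2_{\rm loc}$ for $u$ and weakly for $\mathbf D$. The limit is in $\mathfrak B$, because directional energies are lower semicontinuous.

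For a pair in $\mathfrak B$ with $u\not\equiv0$, put $f=(r^2-|x-x_0|^2)_+$ and define
$$H_{x_0}(r)=\int f^2\,d\nu,\qquad\alpha(x_0,r)=\frac{\int f^3\,d\operatorname{tr}\mathbf D}{6H_{x_0}(r)} .$$
The computation in Lemma 3.3 now has no error terms. With $X=x-x_0$ and $\alpha=\alpha(x_0,r)$, it gives
$$\frac{rH_{x_0}'}{H_{x_0}}=m+4+2\alpha,\qquad r\partial_r\alpha=\frac2{H_{x_0}}\int f^2\,d\big(\mathbf D(X,X)-2\alpha V\cdot X+\alpha^2\nu\big)\ge0 . \tag{3.20}$$
Thus $H_{x_0}$ satisfies a doubling condition, and $u$ vanishes identically on no ball. The limit $\alpha(x_0)=\lim_{r\downarrow0}\alpha(x_0,r)$ exists.

If $\alpha(x_0,\cdot)$ is a constant $\alpha$ on $(0,\infty)$, then (3.20) and positive semidefiniteness give
$$\mathbf DX=\alpha V,\qquad V\cdot X=\alpha\nu . \tag{3.21}$$

**Proposition 3.9.** *If $(u,\mathbf D)\in\mathfrak B$ and $u\not\equiv0$, then $\{\alpha>0\}$ has Hausdorff dimension at most $m-1$. If the link of $\mathcal C$ has diameter less than $\pi$, the dimension is at most $m-2$.*

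*Proof.* We apply Proposition 2.3 to the function $\alpha$ on the set $\{\alpha>0\}$. Let $\alpha_0=\alpha(x_0)>0$ and $r_i\downarrow0$.

Rescale about $x_0$ by $r_i$, and normalise so that $H_0(1)=1$. By doubling, a subsequence converges to a non-zero pair in $\mathfrak B$ on $\mathbb R^m$. We again denote it by $(u,\mathbf D)$. It satisfies $\alpha(0,\cdot)\equiv\alpha_0$.

Let $e$ be a limit point as in Proposition 2.3. Monotonicity gives $\alpha(e,r)\ge\alpha_0$ for all $r$. On the other hand,
$$H_e(r)\le H_0(r+|e|)=(r+|e|)^{m+4+2\alpha_0}.$$
With monotonicity this gives $\alpha(e,r)\le\alpha_0$. So (3.21) holds about both $0$ and $e$. Subtracting, we find that $e$ lies in the subspace $S=\{e:\mathbf De=0\}$.

If $S=\mathbb R^m$, then (3.21) gives $V=0$ and then $\nu=0$, which is false. This proves the first assertion.

Now assume (2.1), and suppose that $S=\{t=0\}$, where $t=x_m$. Then $\mathbf D$ is a scalar measure times $e_m\otimes e_m$. By the second equation in ($\mathfrak B2$), this measure is $\mathsf c\,dx$ for a constant $\mathsf c>0$. Then (3.21) and $V=\frac12D\nu$ give $\alpha_0=1$ and $\nu=\mathsf ct^2$.

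By ($\mathfrak B1$), $u$ depends only on $t$ and is $\sqrt{\mathsf c}$-Lipschitz. Since $|u|=\sqrt{\mathsf c}\,|t|$, each half of $u$ is a geodesic issuing from the vertex of the metric cone $\mathcal A_Q(Z)$. Such geodesics are rays. Hence
$$u=\sum_j[\![\,|t|\,p_j^\pm]\!]\quad\text{for }\pm t>0,\qquad\sum_j|p_j^\pm|^2=\mathsf c .$$

Write $p_j^\pm=(y_j^\pm,w_j^\pm)$. By ($\mathfrak B3$), the average of $\sum_jy_j^+\cdot y_j^-$ over all relabellings of the $p_j^-$ is zero. Choose a labelling for which this sum is non-negative. Then (2.1) gives
$$\sum_jd(p_j^+,p_j^-)^2\le2(1+\beta)\mathsf c<4\mathsf c .$$

For small $\tau>0$, let $g_j=|t|p_j^\pm$ where $\pm t\ge\tau$. On $[-\tau,\tau]$, let $g_j$ be a constant speed shortest path between its two end values. Then $|Dg|^2\le\frac12(1+\beta)\mathsf c$ in the slab $\{|t|<\tau\}$, and $g=u$ outside it.

Apply ($\mathfrak B4$) with $B'=B_1$ and $d=\tau^{3/2}$. We obtain
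$$\mathsf c|B_1|\le\mathsf c|B_1|-c\,\mathsf c\,\tau+C\mathsf c\,(d+\tau^3/d).$$
This is false for small $\tau$. So $\dim S\le m-2$. $\square$

## 3.7. Blowing up a minimiser

Let $T_i$ be minimisers converging to $Q[\![P]\!]$, each with $0$ in its set $\Sigma$. Suppose that
$$\omega_i:=E_{T_i}(16)\le\Lambda'E_{T_i}(1)$$
for a fixed $\Lambda'$. Then $\omega_i\to0$. Let $\varphi_i$ be given by Proposition 3.7(a), so that $\|\varphi_i\|\to0$. Let $f_i:B_{8/3}\to\mathcal A_Q(Z)$ be given by Proposition 3.2(c) with $R=4$.

The maps $f_i/\sqrt{\omega_i}$ are bounded in $W^{1,2}$. Along a subsequence they converge in $L^2$ to a map $u$, and
$$\omega_i^{-1}\sum_{\text{sheets}}\partial_jf_i\cdot\partial_{j'}f_i\,dz\rightharpoonup\mathbf D_{jj'} .$$

**Lemma 3.10.** *The pair $(u,\mathbf D)$ is in $\mathfrak B$, and $u\not\equiv0$.*

*Proof.* By Proposition 3.2, the quadratic quantities computed from $T_i$, from its measure $\sigma$ and from $f_i$ differ by $o(\omega_i)$. Also, $q$ tends to $|p|^2$ because $\|\varphi_i\|\to0$.

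By (3.6), $V_j$ is the limit of the measures $\omega_i^{-1}z_\#(u\cdot p_j\,\sigma)$ associated with $T_i$. So the matrix in ($\mathfrak B1$) is a limit of Gram matrices. The second part of ($\mathfrak B1$) is lower semicontinuity.

Dividing (3.7) and (3.8) by $\omega_i$ gives ($\mathfrak B2$). The bound $\mathbf m(\varphi_i,4)\le\omega_i^{3/4}=o(\sqrt{\omega_i})$ gives ($\mathfrak B3$).

For ($\mathfrak B4$), apply Lemma 3.1 with $f=f_i$ and $f'=\sqrt{\omega_i}\,g$. Divide by $\omega_i$ and use (3.2). The terms containing $\varkappa$ or $\mathfrak b$ tend to zero.

Finally, (E2) gives $\omega_i\le C\Lambda'H_{\varphi_i}(2)$. So $H_0(2)>0$ in the limit. $\square$

**Lemma 3.11 (Persistence of points of density $Q$).** *Let $X_i=(x_i,y_i,o)\in\overline{\mathbf B}_1$ satisfy $\Theta_{T_i}(X_i)\ge Q$ and $x_i\to x_0$. Then $\alpha(x_0)\ge1/2$.*

*Proof.* Suppose that $\alpha(x_0)<1/2$. Put $c_i=y_i-\varphi_i(x_i)$, which tends to $0$. The graph of $\varphi_i+c_i$ is minimal and passes through $X_i$. Use it as the reference, and move the origin to $X_i$. The estimates of Sections 3.2 and 3.3 are local, so they remain valid at small radii. Write $H$, $N$ and $W(r)$ for the resulting quantities, and put $\hat H(r)=r^{-m-6}H(r)$.

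Let $\tilde\omega_i=\omega_i+|c_i|^2$, and pass to a subsequence with $\omega_i/\tilde\omega_i\to\varsigma\in[0,1]$. By ($\mathfrak B3$) the cross term vanishes in the limit, and
$$H(r)/\tilde\omega_i\to\varsigma H_{x_0}(r)+(1-\varsigma)\,c\,r^{m+4}.$$
The derivatives in $r$ converge too, locally uniformly. By (3.20), for every sufficiently small fixed $r_0$ and all large $i$,
$$N<m+5\ \text{ on }[r_0,8r_0],\qquad W(8r_0)\le C_2\hat H(r_0).$$
Here $C_2$ is independent of $i$, and we may take it as large as we like.

Put $r_l=2^{-l}r_0$, and let $\varepsilon_2$ be small in terms of $C_2$. We show by induction on $l$ that, as long as $\hat H(r_{l'})\le\varepsilon_2$ for all $l'<l$,
$$N\le m+\tfrac{11}2\ \text{ on }[r_l,8r_0],\qquad W(8r_l)\le C_2\hat H(r_l). \tag{3.22}$$
The first inequality implies that $\hat H$ grows by a factor of at least $\sqrt2$ each time the radius is halved.

Assume (3.22) and $\hat H(r_l)\le\varepsilon_2$. Let $r\in[r_{l+1},r_l]$, and suppose $N\le m+6$ on $[r,r_l]$. Then $\hat H(r)\ge\hat H(r_l)$, and Lemma 3.3 with $R=8r_l$ gives
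$$N(r)\le N(r_l)+C\big(r_l+C_2^3\hat H(r_l)^\gamma\big).$$
The increments from all the steps sum to at most $Cr_0+CC_2^3\varepsilon_2^\gamma$. This is at most $1/2$ if we choose first $r_0$ and then $\varepsilon_2$ small. By continuity, the first inequality in (3.22) extends to $r_{l+1}$.

For the second, (3.9) gives
$$W(4r_l)\le C\hat H(8r_l)+C\big(C_2\hat H(r_l)\big)^{1+\gamma}\le C_2\hat H(r_{l+1}).$$
This completes the induction.

Since $\hat H(r_l)$ grows geometrically, there is a first $l=l(i)$ with $\hat H(r_l)>\varepsilon_2$. We have $l(i)\to\infty$, because $\tilde\omega_i\to0$. At this index,
$$\hat H(r_l)>\varepsilon_2,\qquad\hat H(r_l)\ge\sqrt2\,\hat H(2r_l),\qquad W(16r_l)\le C_2\varepsilon_2 . \tag{3.23}$$

The density of $T_i$ at $X_i$ is at least $Q$, and its mass ratio in $\mathbf B_1(X_i)$ tends to $Q$. By (F2) and (F3), the rescalings $(T_i)_{X_i,r_l}$ subconverge to a cone with vertex $0$. The rescaled references converge to $P$.

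By (3.23) and Proposition 3.2(a), the rescaled supports over $B_4$ are uniformly bounded. So $\hat H(r_l)$ and $\hat H(2r_l)$ converge to the corresponding quantities for the cone and the plane $P$. These two limits are finite, and they are equal by homogeneity. This contradicts (3.23). $\square$

## 3.8. Proof of Theorem C

Let $d=m-1$ in case (i) and $d=m-2$ in case (ii). By (F4) and Lemma 2.1, every tangent cone $T_\infty$ at a point of $\Sigma$ either is planar or has $\dim S(T_\infty)\le d$.

By Proposition 2.3 with $f=\Theta_T$, and by (F3), the points of $\Sigma$ with no planar tangent cone form a set of dimension at most $d$. If $\ell<m$ there are no other points. In general, every other point lies in one of the sets
$$\Sigma_Q=\Sigma\cap\{\Theta_T=Q\},\qquad Q=1,2,\dots$$

Suppose that $\mathcal H^s(\Sigma_Q)>0$ for some $Q$ and some $s>d$. By the density theorem for Hausdorff content, after a translation we have $0\in\Sigma_Q$ and radii $r_i\downarrow0$ with
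$$\mathcal H^s_\infty(\Sigma_Q\cap\mathbf B_{r_i})\ge c\,r_i^s .$$
After enlarging the radii by a bounded factor, we may assume $r_i=16^{-J_i}$ for integers $J_i$.

Pass to a subsequence such that $T_i=T_{0,r_i}$ converges to a tangent cone $T_\infty$, and the closures of $r_i^{-1}(\Sigma_Q\cap\mathbf B_{r_i})$ converge in the Hausdorff distance to a compact set $\mathcal S$. Hausdorff content is upper semicontinuous under this convergence, so $\mathcal H^s_\infty(\mathcal S)>0$.

By upper semicontinuity of the density, $\mathcal S\subset S(T_\infty)$. Hence $\dim S(T_\infty)>d$, and $T_\infty$ is planar. After a rotation of the axis, $T_\infty=Q[\![P]\!]$ and $\mathcal S\subset P$.

By Corollary 3.8, the ratios $E_{T_i}(16)/E_{T_i}(1)$ are bounded. So Section 3.7 produces a non-zero pair in $\mathfrak B$ on $B_{8/3}$. Every point of $\mathcal S$ is a limit of points of density $Q$ for $T_i$. By Lemma 3.11, $\mathcal S\subset\{\alpha\ge1/2\}$.

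Proposition 3.9 now gives $\dim_{\mathcal H}\mathcal S\le d<s$, which contradicts $\mathcal H^s_\infty(\mathcal S)>0$. Hence $\dim_{\mathcal H}\Sigma_Q\le d$ for every $Q$. This proves Theorem C, and with it Theorems A and B. $\square$
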